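\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\mathbb R^d}
\newcommand{\la}{\mathcal L_a}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Non-uniqueness in the whole supercritical range]{Non-uniqueness for the Hardy-H\'enon heat equation with an inverse square potential in the whole supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

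\begin{document}
\subjclass[2020]{35K58, 35A02, 35K67, 35C06}
\keywords{Hardy-H\'enon equation, inverse square potential, non-uniqueness, Joseph-Lundgren exponent, self-similar solution}

\begin{abstract}
We prove that uniqueness for
\[\partial_tu-\Delta u+a|x|^{-2}u=|x|^\gamma|u|^{\alpha-1}u\]
fails in every scale supercritical weighted Lebesgue space, for all $d\ge2$, $a,\gamma\in\R$ and $\alpha>1$. One initial datum generates a continuum of solutions, all classical for positive time. The proof produces a linearly unstable forward self-similar solution for every choice of the parameters.

For $a=\gamma=0$ and $\alpha\ge\frac{d+2}{d-2}$, a second construction gives a continuum of \emph{positive global} solutions with the same compactly supported datum. Consequently $q=d(\alpha-1)/2$ is the exact threshold for uniqueness in $L^q(\rd)$ for the equation $\partial_tu-\Delta u=u^\alpha$, for every $\alpha>1+2/d$. This was known below the Joseph-Lundgren exponent.
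\end{abstract}
\maketitle

\section{Introduction}
\subsection{Non-uniqueness in supercritical weighted Lebesgue spaces}
Let $\la=-\Delta+a|x|^{-2}$ and $F_\alpha(z)=|z|^{\alpha-1}z$, and consider the Cauchy problem
\begin{equation}\label{hhe}
\begin{cases}\partial_tu+\la u=|x|^\gamma F_\alpha(u)\\ u(0,x)=u_0(x)\end{cases}\qquad(t,x)\in(0,T]\times\rd,
\end{equation}
where $u$ is real valued, $a,\gamma\in\R$ and $\alpha>1$. The data are taken in the space $L^q_s(\rd)$ with norm $\||\cdot|^sf\|_{L^q}$, $1\le q<\infty$. The equation is invariant under $u\mapsto\lambda^{\tau_c}u(\lambda^2t,\lambda x)$, and this multiplies the norm of the datum by $\lambda^{\tau_c-\tau}$, where
\[
\tau=s+\frac dq,\qquad\tau_c=\frac{2+\gamma}{\alpha-1}.
\]
The space $L^q_s$ is called subcritical, critical or supercritical according as $\tau<\tau_c$, $\tau=\tau_c$ or $\tau>\tau_c$.

Let $a\ge-(\frac{d-2}2)^2$ and let $\sigma_-\le\sigma_+$ be the roots of $\sigma^2-(d-2)\sigma-a=0$. Bhimani, Haque and Ikeda \cite{BHI} proved local well-posedness of \eqref{hhe} for $\tau\le\tau_c$, with uniqueness in a Kato space, under the side conditions
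\begin{equation}\label{side}
1<q<\infty,\qquad\sigma_-<\tau<\sigma_++2,\qquad s\ge\tfrac\gamma{\alpha-1},\qquad s>\sigma_--\tfrac d\alpha.
\end{equation}
For $\tau>\tau_c$ and suitable $\alpha$ they found data with no positive solution. The purpose of this article is to decide whether \emph{uniqueness} must also break down as soon as $\tau>\tau_c$. For large $d$ and $\alpha$ the question was open even when $a=\gamma=0$, see Remark \ref{history}.

\begin{definition}
A \emph{classical $L^q_s$-solution} on $[0,T]$ is a function
\[u\in C([0,T],L^q_s(\rd))\cap L^\infty_{loc}((0,T],L^\infty(\rd))\]
with $u(0)=u_0$ which solves the equation classically for $t>0$ and $x\ne0$. If $a=\gamma=0$ we require this at $x=0$ as well, which is automatic for $d\ge2$.
\end{definition}

Our first theorem answers the question with no restriction on $a,\gamma,\alpha$.

\begin{theorem}[Non-uniqueness: supercritical case]\label{main}
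Let $d\ge2$, $a,\gamma\in\R$, $\alpha>1$ and $N\ge0$. There exist $u_0\in C^2(\rd\setminus\{0\})$, with bounded support and $|u_0|\le C|x|^{-\tau_c}$, and a continuum of distinct functions $u$ with the following properties. Each $u$ is a classical $L^q_s$-solution of \eqref{hhe} on $[0,1]$ for every $(q,s)$ with $\tau>\tau_c$, and
\begin{equation}\label{bound}
|u(t,x)|\le C|x|^N(|x|^2+t)^{-\frac{N+\tau_c}2}e^{-c|x|^2}.
\end{equation}
\end{theorem}

\begin{remark}\label{history}
Most of the earlier work concerns the case $a=\gamma=s=0$, that is
\begin{equation}\label{nlh}
\partial_tu-\Delta u=|u|^{\alpha-1}u,\qquad u(0)=u_0\in L^q(\rd).
\end{equation}
Put
\[
q_c=\frac{d(\alpha-1)}2,\qquad\alpha_S(d)=\frac{d+2}{d-2},\qquad\alpha_{JL}(d)=1+\frac4{d-4-2\sqrt{d-1}},
\]
with $\alpha_S=\infty$ for $d\le2$ and $\alpha_{JL}=\infty$ for $d\le10$. Here $\tau>\tau_c$ means $q<q_c$.
\begin{enumerate}
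\item If $q>q_c$ or $q=q_c>1$, classical $L^q$-solutions exist and are unique. This is due to Weissler \cite{W80} and Brezis-Cazenave \cite{BC}, see \cite[Section 15]{QS}. For $q=q_c=1$, Torebek \cite{T} recently found a positive solution with $u_0=0$.
\item If $1\le q<q_c$ and $\alpha<\alpha_S$, Haraux and Weissler \cite{HW} found a positive classical $L^q$-solution with $u_0=0$. For sign-changing solutions in this range see \cite{CDNW}.
\item For $\alpha_S\le\alpha<\alpha_{JL}$, non-uniqueness from multiples of $|x|^{-2/(\alpha-1)}$ goes back to Galaktionov-V\'azquez \cite{GV} and Souplet-Weissler \cite{SW}. Glogi\'c, Hofmanov\'a, Lange and Luongo \cite{GHLL} proved non-uniqueness in $L^q(\rd)$ for all $1\le q<q_c$ when $d\ge3$ and $\alpha<\alpha_{JL}$. See \cite{HM} for other nonlinearities.
\item For $\alpha\ge\alpha_{JL}$ it is shown in \cite{GHLL} that no radial forward self-similar solution is linearly unstable, so their argument stops at $\alpha_{JL}$. Non-unique \emph{weak} continuations past a blow-up time were found by Fila and Mizoguchi \cite{FM}. We know of no earlier proof that uniqueness of classical $L^q$-solutions fails for $q<q_c$ and $\alpha\ge\alpha_{JL}$.
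\item For uniqueness and non-uniqueness when $a=0$ and $\gamma\ne0$, see \cite{CITT}.
\end{enumerate}
\end{remark}

\begin{remark}
Theorem \ref{main} has the following consequences.
\begin{enumerate}
\item[--] Under \eqref{side} and for large $N$, our solutions are integral solutions and lie in the Kato spaces used in \cite{BHI}, see Remark \ref{integral}. So the hypothesis $\tau\le\tau_c$ in the uniqueness statement of \cite{BHI} is necessary.
\item[--] If $u,v$ are two of these solutions, the regular data $u(t_1)$ and $v(t_1)$ both tend to $u_0$ as $t_1\to0$, while the corresponding solutions stay apart. Hence the flow on regular data has no extension which is continuous at $u_0$ in $L^q_s$.
\end{enumerate}
\end{remark}

Theorem \ref{main} comes from an instability. In the variables $y=x/\sqrt t$ and $\log t$, the linearization at $t^{-\tau_c/2}U(y)$ is
\[
\mathcal A_U=-\la+\tfrac12y\cdot\nabla+\tfrac{\tau_c}2+\alpha|y|^\gamma|U|^{\alpha-1}.
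\]

\begin{theorem}[Unstable self-similar solutions]\label{expander}
Let $d,a,\gamma,\alpha,N$ be as in Theorem \ref{main} and let $\Lambda>0$. The equation in \eqref{hhe} has a solution $t^{-\tau_c/2}U(x/\sqrt t)$, with $|U(y)|\le C|y|^N(1+|y|)^{-N-\tau_c}$, such that the largest Dirichlet eigenvalue of $\mathcal A_U$ on some ball away from the origin exceeds $\Lambda$.
\end{theorem}

For $a=\gamma=0$ the operator $\mathcal A_U$ is self-adjoint with compact resolvent in $L^2(e^{|y|^2/4}dy)$, so it has an eigenvalue larger than $\Lambda$ there. Thus the obstruction found in \cite{GHLL} is an effect of radial symmetry.

\begin{remark}
Here are the ideas behind Theorems \ref{main} and \ref{expander}.
\begin{enumerate}
\item We build a homogeneous steady state $\Psi$ which is positive in a wedge of small angle $\pi/A$, odd across its faces, and singular on its edge. A solution starting slightly below $\Psi$ in the wedge is regular. It leaves $\Psi$ along a front which moves out from the edge.
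\item By oddness, the position of the front is governed by a one-dimensional \emph{Dirichlet} eigenvalue $\nu_D$. Perturbations which break the symmetry grow according to the \emph{periodic} eigenvalue $\nu_P>\nu_D$. This gap produces an unstable eigenvalue of order $A$ just ahead of the front. The parameters $d,a,\gamma$ contribute only terms of order one.
\item Deducing non-uniqueness from an unstable self-similar solution is the scheme of Jia and \v Sver\'ak \cite{JS}, which is also used in \cite{GHLL}. For the Navier-Stokes equations, symmetry breaking appears in \cite{GS} and the lifting of a planar instability in \cite{ABC}. The concave change of unknown in Lemma \ref{minimal} is a variant of a device from \cite{BCMR}.
\end{enumerate}
\end{remark}

\subsection{Positive solutions of the classical heat equation}
The solutions above change sign, and one may hope that positivity restores uniqueness for $\alpha\ge\alpha_{JL}$. It does not.

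\begin{theorem}[Non-uniqueness of positive global solutions]\label{positive}
Let $d\ge3$ and $\alpha\ge\alpha_S$. There is $u_0\in C^\infty(\rd\setminus\{0\})$, with bounded support and
\[0\le u_0(x)\le C|x|^{-\frac2{\alpha-1}},\]
for which \eqref{nlh} has a continuum of distinct positive solutions on $(0,\infty)\times\rd$. Each is a classical $L^q$-solution on $[0,T]$ for all $T>0$ and all $1\le q<q_c$.
\end{theorem}

Together with parts (1) and (2) of Remark \ref{history}, this settles the uniqueness problem for \eqref{nlh}.

\begin{corollary}
Let $d\ge1$, $\alpha>1$ and $1\le q<\infty$. Classical $L^q$-solutions of \eqref{nlh} are determined by their initial data if and only if $q>q_c$ or $q=q_c>1$. The same equivalence holds in the class of nonnegative solutions.
\end{corollary}

\begin{remark}
We add some comments on Theorem \ref{positive}.
\begin{enumerate}
\item[--] The datum lies in the critical Lorentz space $L^{q_c,\infty}$. The construction also gives $|\nabla u_0|\le C|x|^{-\frac{\alpha+1}{\alpha-1}}$, so $u_0\in H^1\cap L^{\alpha+1}$ when $\alpha>\alpha_S$.
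\item[--] For every $\alpha\ge\alpha_S$ there is an unstable positive steady state depending on $k\le d$ of the variables. The datum is a sum of truncated copies of it at the scales $\lambda^j$. Each copy has a small hole, whose missing mass equals the mass delivered by the finer copies. If that mass arrives, the copy stays near equilibrium for a long time. If part of it is withheld, the instability amplifies the shortfall and passes it to the next scale.
\item[--] Lacunary data in which finer scales steer coarser ones were used by Coiculescu and Palasek \cite{CP} for the Navier-Stokes equations, with a different mechanism.
\item[--] We do not decide whether the solutions in Theorem \ref{main} can be taken positive when $(a,\gamma)\ne(0,0)$.
\end{enumerate}
\end{remark}

Section \ref{prelim} contains the tools we need. Theorems \ref{main} and \ref{expander} are proved in Section \ref{S3}. Theorem \ref{positive} is proved in Section \ref{S4}, which is independent of Section \ref{S3}.

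\section{Preliminaries}\label{prelim}
\noindent\textbf{Notations}: We put $m=\frac2{\alpha-1}$ and $\|f\|_p=\|f\|_{L^p(\rd)}$. The letters $c,C$ denote positive constants, and $X\lesssim Y$ stands for $X\le CY$. We fix a smooth nonincreasing $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$, and write $\chi(x)=\chi(|x|)$. The principal eigenvalue of an operator is its largest one. The comparison principle and interior parabolic estimates are used freely, see \cite{QS}.

\subsection{Two comparison lemmas}
\begin{lemma}\label{tail}
Let $u$ be continuous on $[0,T]\times\overline{B(x,r)}$ with $u(0)=0$ and $|u|\le M$, and let $|\partial_tu-\Delta u|\le L|u|$ in the interior. Then
\[|u(t,x)|\le2dMe^{Lt-\frac{r^2}{4dt}}\qquad(0<t\le T).\]
\end{lemma}
\begin{proof}
For $b>0$, compare $\pm u(t,y)$ with $2Me^{(L+b^2)t-br/\sqrt d}\sum_i\cosh(b(y_i-x_i))$. This function is at least $M$ when $|y-x|=r$. Then take $y=x$ and $b=r/(2t\sqrt d)$.
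\end{proof}

\begin{lemma}[cf. \cite{W81}]\label{small}
Let $f\ge0$ be bounded, $0<T\le\infty$ and $\int_0^T\|e^{t\Delta}f\|_\infty^{\alpha-1}dt\le2^{-\alpha}$. Then the solution of \eqref{nlh} with datum $f$ exists up to time $T$ and is at most $2e^{t\Delta}f$.
\end{lemma}
\begin{proof}
The function $\big(1+2^\alpha\int_0^t\|e^{t'\Delta}f\|_\infty^{\alpha-1}dt'\big)e^{t\Delta}f$ is a supersolution.
\end{proof}

\subsection{Steady states}
\begin{theorem}[see {\cite[Section 9]{QS}} and {\cite[Theorem 1]{F}}]\label{farina}
Let $k\ge3$ and $\alpha\ge\alpha_S(k)$. The radial solution of $\Delta\Phi+\Phi^\alpha=0$ in $\R^k$ with $\Phi(0)=1$ is positive and decreasing, and
\begin{equation}\label{Phi}
(1+|x|)^{2-k}\lesssim\Phi(x)\lesssim(1+|x|)^{-m}.
\end{equation}
If $\alpha<\alpha_{JL}(k)$, then $\int|\nabla\phi|^2<\int\alpha\Phi^{\alpha-1}\phi^2$ for some $\phi\in C_c^1(\R^k)$.
\end{theorem}

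Let $H_0$ be the odd $2\pi$-periodic solution of $H_0''+F_\alpha(H_0)=0$ which is positive on $(0,\pi)$. Put
\[\mathcal H=\partial_\vartheta^2+\alpha|H_0(\vartheta)|^{\alpha-1}.\]
Let $\nu_D$ be the principal Dirichlet eigenvalue of $\mathcal H$ on $(0,\pi)$ and $\nu_P$ the principal eigenvalue on $\pi$-periodic functions. Let $\varphi_D,\varphi_P$ be positive eigenfunctions.

\begin{lemma}\label{gap}
We have $\nu_P>\nu_D>0$, and all other Dirichlet eigenvalues are negative.
\end{lemma}
\begin{proof}
Since $\mathcal HH_0=(\alpha-1)H_0^\alpha$ on $(0,\pi)$, we have $\nu_D>0$. The $\pi$-periodic extension of $\varphi_D$ is admissible for $\nu_P$. It has zeros, so it is not a principal eigenfunction, and $\nu_P>\nu_D$. The potential is symmetric about $\pi/2$, so the second Dirichlet eigenvalue is the principal one on $(0,\pi/2)$. It is negative because $\mathcal HH_0'=0$ and $H_0'>0$ on $[0,\pi/2)$.
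\end{proof}

\section{Unstable self-similar solutions and non-uniqueness}\label{S3}
We first construct the singular steady state (Proposition \ref{steady}), then regular solutions below it (Lemma \ref{minimal}), and then show that they are unstable (Proposition \ref{unstable}).

Write $x=(\varrho\cos\theta,\varrho\sin\theta,x'')$ with $x''\in\R^{d-2}$. For an integer $j\ge2$ let
\[\W_j=\{\varrho>0,\ 0<\theta<\pi/j\}.\]
A function is \emph{$j$-odd} if it is odd under reflection in each hyperplane containing a half-plane $\theta\in\frac\pi j\mathbb Z$. Such a function is determined by its values in $\W_j$. If it is continuous off the origin, it vanishes on $\partial\W_j\setminus\{0\}$.

\subsection{A singular steady state in a thin wedge}
Put
\[\beta=\frac\gamma{\alpha-1},\qquad\omega(x)=|x|^{-\beta}\varrho^{-m},\qquad\zeta=\operatorname{arsinh}\frac{|x''|}\varrho.\]
Then $\omega$ is homogeneous of degree $-\tau_c$ and $|x|^\gamma\omega^{\alpha-1}=\varrho^{-2}$.

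\begin{proposition}\label{steady}
For every large integer $A$, the equation $\la\Psi=|x|^\gamma F_\alpha(\Psi)$ has an $A$-odd solution $\Psi\in C^2(\{\varrho>0\})$ of the form
\begin{equation}\label{Psi}
\Psi=A^m\omega(x)H(A\theta,\zeta),\qquad|H(\vartheta,\zeta)-H_0(\vartheta)|\le CA^{-2}|H_0(\vartheta)|,
\end{equation}
with $C$ independent of $A$.
\end{proposition}
\begin{proof}
Let $d\ge3$. We have $\varrho^2|\nabla\zeta|^2=1$, $\varrho^2\Delta\zeta=\frac{d-3}{\sinh\zeta\cosh\zeta}$ and $\varrho^2\nabla\log\omega\cdot\nabla\zeta=m\tanh\zeta$. So the equation for $\Psi$ in $\W_A$ reads
\begin{equation}\label{Heq}
\partial_\vartheta^2H+A^{-2}(\mathcal P+p(\zeta))H+H^\alpha=0,\qquad H(0,\zeta)=H(\pi,\zeta)=0,
\end{equation}
where $\mathcal P=\partial_\zeta^2+b(\zeta)\partial_\zeta$ and
\[
b=\frac{d-3}{\sinh\zeta\cosh\zeta}+2m\tanh\zeta,\qquad
p=-\frac{\varrho^2\la\omega}{\omega}=m^2+\frac{\beta(\beta+2+2m-d)-a}{\cosh^2\zeta}.
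\]
We regard functions of $\zeta$ as radial functions of $\xi=\zeta x''/|x''|\in\R^{d-2}$, which depends smoothly on $x$ for $\varrho>0$. Then $\mathcal P$ is $\Delta_\xi$ plus a smooth bounded drift. Let $X$ and $Y$ be the spaces of functions in $C^1[0,\pi]$ and $C[0,\pi]$ vanishing at both ends. Put $\mathbf X=C_b([0,\infty),X)$ and $\mathbf Y=C_b([0,\infty),Y)$.

{\it Claim:} $\mathcal H+A^{-2}\mathcal P$ has a linear right inverse $\mathbf Y\to\mathbf X$ of norm $O(A)$.

{\it Proof of Claim:} Split $f\in\mathbf Y$ as $f=f_1(\zeta)\varphi_D+f_2$, where $f_2(\cdot,\zeta)\perp\varphi_D$. By Lemma \ref{gap} and parabolic smoothing, the Dirichlet semigroup satisfies $\|e^{t\mathcal H}\|_{Y\to X}\lesssim t^{-1/2}e^{-ct}$ on $\varphi_D^\perp$. The semigroup $e^{t\mathcal P}$ is given by a probability kernel in $\xi$. Hence
\[G_2=-\int_0^\infty e^{tA^{-2}\mathcal P}e^{t\mathcal H}f_2\,dt\]
satisfies $\|G_2\|_{\mathbf X}\lesssim\|f\|_{\mathbf Y}$, and $(\mathcal H+A^{-2}\mathcal P)G_2=f_2$ in distributions.

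For the remaining mode we solve the initial value problem
\[A^{-2}(G_1''+bG_1')+\nu_DG_1=f_1,\qquad G_1(0)=G_1'(0)=0.\]
Let $E=A^{-2}(G_1')^2+\nu_DG_1^2$. Since $b\ge0$, we have $E'\le2A\sqrt E\,|f_1|$. So $\sqrt E\le A\sup|f_1|$ on $[0,1]$. On $[1,\infty)$ the function $b$ is bounded and $b\ge b_1>0$. For large $A$, the quantity $\tilde E=E+b_1A^{-2}G_1G_1'$ is comparable to $E$ there, and
\[
\tilde E'\le-b_1E-b_1bA^{-2}G_1G_1'+(2G_1'+b_1G_1)f_1\le-c\tilde E+CA\tilde E^{1/2}|f_1|.
\]
Thus $\sup|G_1|\lesssim A\sup|f_1|$, and $G_1\varphi_D+G_2$ is the required solution. This proves the claim.

Let $H_1\in X$ solve $\mathcal HH_1=-H_0$, and write $H=H_0+A^{-2}pH_1+G$. Then \eqref{Heq} becomes
\begin{equation}\label{Geq}
(\mathcal H+A^{-2}\mathcal P)G=-A^{-4}(\mathcal Pp+p^2)H_1-A^{-2}pG-Q(A^{-2}pH_1+G),
\end{equation}
where $Q(z)=(H_0+z)^\alpha-H_0^\alpha-\alpha H_0^{\alpha-1}z$. The functions $p$ and $\mathcal Pp$ are bounded. Every $z\in X$ satisfies $|z|\lesssim\|z\|_XH_0$. So for small $z,\tilde z\in X$,
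\[\|Q(z)-Q(\tilde z)\|_Y\lesssim(\|z\|_X+\|\tilde z\|_X)\|z-\tilde z\|_X.\]
On the ball $\|G\|_{\mathbf X}\le A^{-2}$, the right side of \eqref{Geq} is therefore $O(A^{-4})$ in $\mathbf Y$, with Lipschitz constant $O(A^{-2})$. The claim and the contraction principle give a solution in this ball, and the bound in \eqref{Psi} follows. The odd periodic extension of $H$ in $\vartheta$ is $C^2$ in $(\vartheta,\xi)$ by elliptic regularity.

If $d=2$, then $\zeta=0$ and $\mathcal P$ is absent. The same argument applies with the inverse $\mathcal H^{-1}$.
\end{proof}

\subsection{Regular solutions below the steady state}
Increasing $N$ only strengthens the theorems, so we assume $\gamma+N(\alpha-1)\ge0$. For an integer $n$ put
\[
g(t,x)=|x|^N(|x|^2+t)^{-\frac{N+\tau_c}2},\qquad h=g\cdot\Big(2-\frac{n^2x_2^2}{\pi^2|x|^2}\Big).
\]
Both functions are invariant under the scaling of the equation. We have $g\le h\le2g$ in $\W_n$, and
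\begin{equation}\label{g}
g\le|x|^{-\tau_c},\qquad|x|^\gamma g^{\alpha-1}\le(|x|^2+t)^{-1}.
\end{equation}
Also $|(\partial_t+\la)g|\lesssim|x|^{-2}g$, and the same holds with $|x|^{-2}g$ in place of $g$. These functions are radial, while $\Delta(x_2^2/|x|^2)=2|x|^{-2}(1-dx_2^2/|x|^2)$. So we can fix $n$ so large that
\begin{equation}\label{h}
(\partial_t+\la)h\ge|x|^{-2}h,\qquad(\partial_t+\la)(|x|^{-2}h)\ge0\qquad\text{in }\W_n.
\end{equation}
From now on $A$ is a large multiple of $n$. Then $\W_A\subset\W_n$, and $A$-odd functions are $n$-odd. For $K\ge2$ put
\[u_0^K=(1-\tfrac1K)\,\chi(\zeta/K)\,\chi(x/K)\,\Psi.\]
This function vanishes near $\{\varrho=0\}\setminus\{0\}$. It belongs to $C^2(\rd\setminus\{0\})$ and is $O(|x|^{-\tau_c})$.

\begin{lemma}\label{minimal}
There is an $A$-odd solution $u^K\in C([0,\infty)\times(\rd\setminus\{0\}))$ of \eqref{hhe} with datum $u_0^K$, classical for $t>0$, such that in $\W_A$:
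\begin{enumerate}
\item $0\le u^K\le\min(\Psi,Mh)$ for some $M=M(A,K)$;
\item $u^K$ is nondecreasing in $K$;
\item $\lambda^{\tau_c}u^K(\lambda^2t,\lambda x)$ is nonincreasing in $\lambda>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\Theta(z_1,z_2)=(z_1^{1-\alpha}+z_2^{1-\alpha})^{-\frac1{\alpha-1}}$ on $(0,\infty)^2$ is concave, increasing and homogeneous of degree one, and $\partial_1\Theta=(\Theta/z_1)^\alpha$. By \eqref{h}, $\bar u=\Theta(\Psi,Mh)$ satisfies
\[
(\partial_t+\la)\bar u\ge\partial_1\Theta\cdot|x|^\gamma\Psi^\alpha=|x|^\gamma\bar u^\alpha\qquad\text{in }\W_A.
\]
Clearly $\bar u\le\min(\Psi,Mh)$. Since $\Psi/h(0)$ is bounded on $\{\zeta\le K\}$, we have $u_0^K\le\bar u(0)$ for large $M$.

For $j>K$, solve the equation in the annulus $\mathcal O_j=\{1/j<|x|<j\}$ with zero boundary values and datum $(1-\chi(jx/2))u^K_0$. The solution is $A$-odd. In $\W_A$ it lies between $0$ and $\bar u$, so it is global, and it increases with $j$. Let $u^K$ be the limit. Then (1) holds. By construction, $u^K$ lies below every nonnegative solution in $\W_A$ with a larger datum. This gives (2). It also gives (3), because for $\lambda\le1$ the rescaling replaces $\chi(x/K)$ by the larger factor $\chi(\lambda x/K)$.
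\end{proof}

\begin{proposition}[Symmetry-breaking instability]\label{unstable}
For every $\Lambda>0$ there exist $A$, $K$ and a ball $B$ with $\overline B\subset\W_n$ such that the principal Dirichlet eigenvalue of $\mathcal A_{u^K(1)}$ on $B$ exceeds $\Lambda$.
\end{proposition}
\begin{proof}
In this proof the constants do not depend on $A$. By Lemma \ref{gap} we can fix $\kappa>0$ with
\[16\nu_D<\kappa^2<16\nu_P.\]
Let $u^\infty=\lim_{K\to\infty}u^K$, which is a classical solution for $t>0$ and $\varrho>0$.

{\it Step 1: position of the front.} In $\W_A$, the function $Z=\Psi-u^\infty$ satisfies $0\le Z\le\Psi-u^K$ for all $K$. So it vanishes continuously at $t=0$ and on the faces of the wedge, where $\varrho>0$. By convexity,
\[\mathcal MZ\le0,\qquad\mathcal M:=\partial_t+\la-\alpha|x|^\gamma\Psi^{\alpha-1}.\]
Put $z=\varrho^2/t$ and
\[\overline Z=C_0A^m\omega(x)\varphi_D(A\theta)e^{(\kappa A-z)/8},\]
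where $C_0\varphi_D\ge H$ on $(0,\pi)$. We have
\[
\varrho^2(\partial_t-\Delta)e^{-z/8}=\Big(\frac{z^2}{16}+\frac z2\Big)e^{-z/8},\qquad
\frac{\varphi_D''}{\varphi_D}+\alpha H^{\alpha-1}=\nu_D+O(A^{-2}).
\]
Since $\varrho\,\partial_\varrho\log\omega$ and $p$ are bounded, it follows that
\[
\frac{\varrho^2\mathcal M\overline Z}{\overline Z}=\frac{z^2}{16}-\nu_DA^2+O(1+z).
\]
For large $A$ this is positive when $z\ge\kappa A$. On $z=\kappa A$ we have $\overline Z\ge\Psi\ge Z$.

For $t_1>0$, compare $Z(t)$ with $\overline Z(t+t_1)$ in the part of $\W_A$ where $\varrho^2>\kappa A(t+t_1)$. There the coefficients of $\mathcal M$ are bounded and $Z$ grows at most polynomially, so $Z(t)\le\overline Z(t+t_1)$. Letting $t_1\to0$ and using oddness, we obtain
\begin{equation}\label{front}
|u^\infty(1,y)-\Psi(y)|\lesssim e^{(\kappa A-\varrho^2)/8}|\Psi(y)|\qquad\text{for }\varrho^2\ge\kappa A.
\end{equation}

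{\it Step 2: a test function ahead of the front.} Fix a small ball $B_0$, centred at a point with $y''=0$, such that $\overline{B_0}\subset\W_n$ and
\[\kappa<\varrho^2\le|y|^2<4\sqrt{\nu_P}\qquad\text{on }\overline{B_0}.\]
Let $B=\sqrt AB_0$. By \eqref{Psi} and \eqref{front}, uniformly on $B$ as $A\to\infty$,
\[
V_\infty:=\alpha|y|^\gamma|u^\infty(1,y)|^{\alpha-1}=\frac{A^2}{\varrho^2}\big(\alpha|H_0(A\theta)|^{\alpha-1}+o(1)\big).
\]
Conjugation by $e^{|y|^2/8}$ turns $\mathcal A_{u^\infty(1)}$ into the symmetric operator
\[\tilde{\mathcal A}=\Delta-\frac{|y|^2}{16}+V_\infty-\frac a{|y|^2}+\frac{\tau_c}2-\frac d4.\]
Fix $0\ne\phi_0\in C_c^\infty(B_0)$ and put $\phi(y)=\phi_0(y/\sqrt A)\varphi_P(A\theta)$. The function $\varphi_P$ is bounded above and away from zero. Integrating by parts and using $\mathcal H\varphi_P=\nu_P\varphi_P$, we get
\[
\int\phi\,\tilde{\mathcal A}\phi\ge\int\Big(\frac{\nu_PA^2}{\varrho^2}-\frac{|y|^2}{16}-o(A)\Big)\phi^2\ge cA\int\phi^2
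\]
for large $A$. Fix $A$ with $cA>\Lambda$. By monotone convergence, the Rayleigh quotient of $\phi$ still exceeds $\Lambda$ when $u^\infty$ is replaced by $u^K$ with $K$ large.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{expander}}]
Take $A,K,B$ from Proposition \ref{unstable}. By Lemma \ref{minimal}, the rescalings $\lambda^{\tau_c}u^K(\lambda^2t,\lambda x)$ increase in $\W_A$ as $\lambda\downarrow0$ and stay below $Mh$. Their limit is a scale invariant solution. Its profile satisfies $|u^K(1)|\le|U|\le2Mg(1)$, and the principal eigenvalue increases with the potential.
\end{proof}

\subsection{Construction of further solutions}
\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Apply Proposition \ref{unstable} with $\Lambda=2$. Write $u=u^K$ and $u_0=u_0^K$. Constants may now depend on $A$ and $K$. We look for solutions $u+w$ with $w$ $n$-odd and nonnegative in $\W_n$. The equation for $w$ is
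\begin{equation}\label{w}
(\partial_t+\la)w=Vw,\qquad V=|x|^\gamma\int_0^1F_\alpha'(u+\sigma w)\,d\sigma.
\end{equation}
All inequalities below are meant for $x\in\W_n$ and $t\le1$.

{\it Step 1: a growing subsolution.} Let $\phi>0$ be the principal eigenfunction of $\mathcal A_{u(1)}$ on $B$, extended by zero. Put
\[\underline w(t,x)=t^{1-\tau_c/2}\phi(x/\sqrt t).\]
Lemma \ref{minimal}(3) gives $|u(1,y)|\le t^{\tau_c/2}|u(t,\sqrt ty)|$. Since the eigenvalue exceeds $2$,
\[(\partial_t+\la)\underline w\le\big(|x|^\gamma F_\alpha'(u)-\tfrac1t\big)\underline w\qquad\text{for }x\in\sqrt tB.\]
By \eqref{g}, scaling and the continuity of $F_\alpha'$, there are $\eps_0,C_1>0$ such that $0\le w\le\eps_0h$ implies
\begin{equation}\label{V}
0\le V\le\frac{C_1}{|x|^2+t},\qquad\text{and}\qquad V\ge|x|^\gamma F_\alpha'(u)-\frac1t\quad\text{for }x\in\sqrt tB.
\end{equation}
For such a solution $w$, an inequality $w\ge c\underline w$ at one time therefore persists up to $t=1$. We enlarge $C_1$ so that $|y|^2<C_1$ on $\overline B$.

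{\it Step 2: shooting.} Fix $\eps\in(0,\eps_0]$. For large $j$ and $\delta\ge0$, solve \eqref{w} in $\mathcal O_j$ with zero boundary values, starting at time $1/j$ from the $n$-odd extension of $\delta\underline w(1/j)$. The solution is $n$-odd and nonnegative in $\W_n$. Call $\delta$ admissible if the solution exists on $[1/j,1]$ and $w\le\eps h$ there.

The value $0$ is admissible, and the admissible set is closed by continuous dependence. By Step 1, an admissible $\delta$ satisfies $\delta\phi\le\eps h(1)$. So $\delta\le C$, independently of $j$. Let $w_j$ be the solution with the largest admissible $\delta$. By continuous dependence again, $w_j=\eps h$ at some point $(t_j,x_j)$ with $x_j\in\W_n\cap\mathcal O_j$.

{\it Step 3: the contact point stays in a compact set.} We have $w_j(1/j)\le Cj^{-1}h$. By \eqref{h} and \eqref{V}, $t^{C_1}h$ is a supersolution of the linear equation \eqref{w}. Hence $w_j\le Cj^{-1}(jt)^{C_1}h$, and so $jt_j\to\infty$.

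In particular $t_j>1/j$. At the contact point we thus have
\[Vw_j=(\partial_t+\la)w_j\ge\eps(\partial_t+\la)h\ge|x_j|^{-2}w_j,\]
which gives $|x_j|^2\ge t_j/C_1$. Next, \eqref{h} gives $(\partial_t+\la)(t|x|^{-2}h)\ge|x|^{-2}h$. So $t|x|^{-2}h$ is a supersolution in the region $|x|^2>C_1t$, where $w_j$ vanishes initially. Therefore
\begin{equation}\label{outer}
w_j\le\eps\min\big(1,C_1t|x|^{-2}\big)h,
\end{equation}
and $|x_j|^2\le C_1t_j$.

It remains to bound $t_j$ from below. Suppose $t_j\le\frac12$, and put $\tilde w_j(t,x)=t_j^{\tau_c/2}w_j(t_jt,\sqrt{t_j}x)$. On each compact subset of $[\frac12,2]\times(\rd\setminus\{0\})$, for large $j$, these functions are uniformly bounded and solve linear equations with uniformly bounded coefficients. By interior H\"older estimates, $\tilde w_j(1)\ge c$ on a ball of radius $c$ about $x_j/\sqrt{t_j}$. Here $c$ depends on $\eps$ but not on $j$. This ball lies in $\W_n$, because $\tilde w_j$ vanishes on $\partial\W_n$. The parabolic Harnack inequality in $\W_n$ gives $\tilde w_j(2)\ge c$ on $\sqrt2B$. Thus $w_j\ge ct_j^{-1}\underline w$ at time $2t_j$. By Step 1, $ct_j^{-1}\phi\le\eps h(1)$, so $t_j\ge c$.

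{\it Step 4: conclusion.} A subsequence of $w_j$ converges locally uniformly in $(0,1]\times(\rd\setminus\{0\})$ to a classical solution $w^\eps$ of \eqref{w}. It satisfies \eqref{outer}, and by Step 3
\[\max_{(0,1]\times\W_n}w^\eps/h=\eps.\]
So the solutions $u+w^\eps$, $0<\eps\le\eps_0$, are distinct. They are $O(g)$. By \eqref{outer} they take the value $u_0$ continuously at $t=0$ for $x\ne0$. Lemma \ref{tail}, applied in $B(x,|x|/2)$ for $|x|\ge2K$, gives \eqref{bound}. In particular $|u+w^\eps|\lesssim|x|^{-\tau_c}e^{-c|x|^2}$, and this function belongs to $L^q_s$ when $\tau>\tau_c$. Dominated convergence gives $u+w^\eps\in C([0,1],L^q_s)$.
\end{proof}

\begin{remark}\label{integral}
Let $a\ge-(\frac{d-2}2)^2$ and $\tau>\tau_c$, assume \eqref{side}, and take $N$ large. Let $v$ be one of our solutions. For $t\ge t_1>0$, \eqref{bound} and interior estimates give $|v|+|x||\nabla v|\lesssim|x|^Ne^{-c|x|^2}$. Cutting $v$ off near $0$ and $\infty$ and removing the cut-off, we obtain Duhamel's formula for $e^{-t\la}$ on $[t_1,t]$. As $t_1\to0$ we obtain it on $[0,t]$, with the integral converging in $L^q_s$ as an improper integral. Moreover \eqref{bound} gives the Kato bounds
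\[\sup_{0<t\le1}t^{\frac12(\tau-k-\frac dr)}\|v(t)\|_{L^r_k}<\infty\qquad\text{for }\sigma_-<k+\tfrac dr\le\tau.\]
\end{remark}

\section{Non-uniqueness of positive solutions}\label{S4}
In this section $d\ge3$ and $\alpha\ge\alpha_S(d)$, so that $q_c=d/m\ge\alpha+1>2$. Until the final limit, a solution means a bounded nonnegative solution of \eqref{nlh}.

\subsection{An unstable steady state}
Let $k\le d$ be the smallest integer such that $\alpha\ge\alpha_S(k)$. Then $k\ge3$ and $\alpha<\alpha_S(k-1)\le\alpha_{JL}(k)$. Take $\Phi$ from Theorem \ref{farina} and regard it as a steady state on $\rd$ depending on $x'=(x_1,\dots,x_k)$.

By Theorem \ref{farina}, the top $\nu$ of the spectrum of $\Delta+\alpha\Phi^{\alpha-1}$ in $L^2(\R^k)$ is positive. The potential tends to zero, so $\nu$ is an eigenvalue, with a bounded eigenfunction $\psi>0$. It is also the top of the spectrum in $L^2(\rd)$.

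The construction has one small parameter $\lambda$. We put
\begin{equation}\label{param}
R=(\log\lambda)^2,\quad S=\lambda^{-\frac m{2d}},\quad\mu=\lambda^{d-m},\quad\eta=\mu S^{-1/2},\quad T=\tfrac1\nu\log(\mu^{-1}S^{1/4}).
\end{equation}
Powers of $R$ are negligible against powers of $S$. Also $\lambda\le S^{-4}$, $\eta\ge2e^{-R}$ and $T\lesssim\sqrt R$. Since $\mu,\eta,S$ are fixed powers of $\lambda$, we can fix $0<\nu_-<\nu<\nu_+$ such that
\begin{equation}\label{rates}
\mu e^{\nu_-T}\to\infty,\qquad\eta e^{\nu_+T}\to0\qquad(\lambda\to0).
\end{equation}
Constants are independent of $\lambda$ unless stated otherwise.

Let $\mathcal T_t$ be the semigroup of $\Delta+\alpha\Phi^{\alpha-1}$ on $L^\infty(\rd)$. For large $C$ we have $(\Delta+\alpha\Phi^{\alpha-1})(1+C\psi)\le\nu_+(1+C\psi)$. Hence
\begin{equation}\label{upper}
\mathcal T_t1\lesssim e^{\nu_+t}.
\end{equation}
Fix $\ell\ge2$ so that the principal Dirichlet eigenvalue $\nu_\ell$ of $\Delta+\alpha\Phi^{\alpha-1}$ on $B_\ell\subset\rd$ exceeds $\nu_-$. Let $\varphi$ be its eigenfunction, with $0<\varphi\le1$. Fix $\eps>0$ so that on $B_\ell$
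\[\Phi>2\eps,\qquad\alpha\Phi^{\alpha-1}-\alpha(\Phi-2\eps)^{\alpha-1}\le\nu_\ell-\nu_-.\]

\begin{lemma}[Growth of differences]\label{growth}
Let $u\ge v$ be solutions on $[t_1,t_2]$ with $u\ge\Phi-\eps$ on $[t_1,t_2]\times B_\ell$. If $(u-v)(t_1)\ge\delta\varphi$, then
\[(u-v)(t)\ge\min(\delta e^{\nu_-(t-t_1)},\eps)\,\varphi\qquad\text{on }[t_1,t_2]\times B_\ell.\]
\end{lemma}
\begin{proof}
In $B_\ell$ the difference $w=u-v$ satisfies $\partial_tw-\Delta w\ge\alpha(\Phi-2\eps)^{\alpha-1}\min(w,\eps)$. The claimed lower bound satisfies the opposite inequality and vanishes on $\partial B_\ell$.
\end{proof}

So deviations from $\Phi$ grow exponentially. In contrast, a truncated copy of $\Phi$ disperses at a cost which is polynomial in its size.

\begin{lemma}[Decay]\label{decay}
There is $K=K(d,\alpha)$ with the following property for all large $R$. If $f$ is continuous, $0\le f\le(1-e^{-R})\Phi$ and $\|f\|_1\le R^{d+1}$, then the solution $u$ with datum $f$ satisfies
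\[\|u(t)\|_1+t^{d/2}\|u(t)\|_\infty\le R^K\qquad(t>0).\]
\end{lemma}
\begin{proof}
We have $u\le\Phi\le1$. Apply Lemma \ref{growth} to $\Phi$ and the translates of $u$ in the last $d-k$ variables. It gives $\Phi-u\ge c$ on $\Sigma=\{|x'|\le1\}$ for $t\ge t_1:=CR$. Next,
\[\frac d{dt}\int u\Phi=-\int u\Phi\,(\Phi^{\alpha-1}-u^{\alpha-1})\le0.\]
Consequently
\begin{equation}\label{diss}
\|u(t)\|_2^2\le R^{d+1},\qquad\int_{t_1}^\infty\!\!\int_\Sigma u\lesssim R^{d+1}.
\end{equation}
Let $0<\delta<1$, and suppose that $u(t,x_0)\ge\delta$ with $t\ge t_1$. Then $|x_0'|\lesssim\delta^{-1/m}$ by \eqref{Phi}. Since $|\nabla u|\lesssim1$, the mass of $u(t)$ in $B(x_0,1)$ is at least $c\delta^{d+1}$. With $t'=\delta^{-2/m}$ we get
\[\int_\Sigma u(t+t')\ge\int_\Sigma e^{t'\Delta}u(t)\ge c\,\delta^{d+1+k/m}.\]
By \eqref{diss}, there is therefore a time $t_2$ with $t_1\le t_2\lesssim R^{d+1}\delta^{-d-1-k/m}$ and $\|u(t_2)\|_\infty\le\delta$. As $\alpha-1>4/d$,
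\[
\int_0^\infty\|e^{t\Delta}u(t_2)\|_\infty^{\alpha-1}dt\le\int_0^\infty\min\big(\delta,t^{-\frac d4}R^{\frac{d+1}2}\big)^{\alpha-1}dt\lesssim\delta^{\alpha-1-\frac4d}R^{\frac{2(d+1)}d}.
\]
Take for $\delta$ a large negative power of $R$. Then $t_2\le R^C$, and Lemma \ref{small} gives $u(t)\le2e^{(t-t_2)\Delta}u(t_2)$ for $t\ge t_2$.

It remains to bound the mass on $[0,t_2]$. Since $u\le1$, we have $u^\alpha\le t_2^{-1}u+t_2^{1/(\alpha-1)}u^2$. Now $\frac d{dt}\int u=\int u^\alpha$, so \eqref{diss} and Gronwall's inequality give $\|u(t)\|_1\le R^C$ for $t\le t_2$.
\end{proof}

\subsection{Adding one scale}
Put
\[\D u(t,x)=\lambda^{-m}u(t/\lambda^2,x/\lambda),\qquad t_*=\lambda^2S,\qquad t_0=8^{-\alpha}.\]
The map $\D$ sends solutions to solutions, and we apply it to initial data as well. Let $\mathcal G$ be the set of global solutions $u$, with continuous datum supported in $B_R$, such that
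\begin{enumerate}
\item[(G1)] $1+u(t,x)\le2(S/t)^{m/2}$ for $0<t\le S$;
\item[(G2)] $u(t,x)\le6$ for $|x|\ge R$ and all $t$;
\item[(G3)] $R^{-1}\le\|u(S)\|_1\le R^{K+1}$ and $\|u(S)\|_\infty\le R^{K+1}S^{-d/2}$.
\end{enumerate}
Let $U$ be the solution with datum
\[U_0=(1-\eta)\,\chi(x/R)\,\Phi.\]
Since $(1-\eta)\Phi$ is a supersolution, $U\le(1-\eta)\Phi$. The mass of a solution is nondecreasing, so $U\in\mathcal G$ by Lemma \ref{decay}.

\begin{proposition}\label{step}
Let $\lambda$ be small enough. For every $\tilde v\in\mathcal G$ there is $\rho\in[\lambda S,1]$ such that the solution $u$ with datum
\[\D\tilde v(0)+(1-\chi(x/\rho))U_0\]
belongs to $\mathcal G$ and satisfies
\begin{gather}
u\le\D\tilde v+2\quad\text{for }t\le t_*,\qquad\quad u\le\Phi\quad\text{for }t\ge t_0,\label{above}\\
u\ge\Phi-\eps\quad\text{on }[t_0,T]\times B_\ell.\label{below}
\end{gather}
\end{proposition}
\begin{proof}
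No constant below depends on $\tilde v$. Let $v=\D\tilde v$ and $M=\|v(t_*)\|_1$. By (G3), $R^{-1}\mu\le M\le R^{K+1}\mu$. We choose $\rho$ so that the hole has exactly this mass:
\begin{equation}\label{match}
\int\chi(x/\rho)U_0\,dx=M.
\end{equation}
Since $\mu^{1/d}=\lambda S^2$, we have
\begin{equation}\label{rho}
R^{-C}\lambda S^2\le\rho\le R^C\lambda S^2\le S^{-1},\qquad\rho^2/t_*\ge S^2.
\end{equation}
Let $z\le U\le1$ be the solution with datum $(1-\chi(x/\rho))U_0$.

{\it Step 1: the two scales hardly interact for $t\le t_*$.} By (G1),
\begin{equation}\label{v}
v+3\le v+\lambda^{-m}\le2(S/t)^{m/2}.
\end{equation}
For $|x|\ge\rho/4$, apply Lemma \ref{tail} and (G2) to $\tilde v$ in the ball of radius $|x|/(2\lambda)$ about $x/\lambda$. This gives $v\lesssim\lambda^{-m}e^{CS-|x|^2/(16dt)}$. For $|x|\le\rho/4$, apply Lemma \ref{tail} to $z$ in $B(x,\rho/4)$. By \eqref{rho} we obtain, with a fixed $c_1>0$,
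\begin{equation}\label{sep}
v\le e^{-c_1(\rho^2+|x|^2)/t}\ \text{ for }|x|\ge\tfrac\rho4,\qquad
z\le e^{-c_1(\rho^2+|x|^2)/t}\ \text{ for }|x|\le\tfrac\rho4.
\end{equation}
Since $v+z$ is a subsolution, $w=u-v-z\ge0$. On any interval $[0,t']\subset[0,t_*]$ where $w\le1$, \eqref{v} gives
\[\partial_tw-\Delta w\le\alpha u^{\alpha-1}\big(w+\min(v,z)\big),\qquad\alpha u^{\alpha-1}\le CS/t.\]
Let $Y=\sup_{0<t\le t'}e^{c_1\rho^2/t}(\|w(t)\|_1+\|w(t)\|_\infty)$. This is finite by \eqref{sep} and Gronwall's inequality, because $u$ is bounded and $w(0)=0$. We have
\[\int_0^te^{-c_1\rho^2/\sigma}\,\frac{d\sigma}\sigma\le\frac t{c_1\rho^2}e^{-c_1\rho^2/t}.\]
So Duhamel's formula gives $Y\le CSt_*\rho^{-2}(Y+2)\le\frac13(Y+2)$, that is $Y\le1$. By continuity, $u$ exists on $[0,t_*]$, and there
\begin{equation}\label{wsmall}
\|w(t)\|_1+\|w(t)\|_\infty\le e^{-S}.
\end{equation}
This proves the first part of \eqref{above}. With \eqref{v} and \eqref{sep}, it also proves (G1) and (G2) for $t\le t_*$.

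{\it Step 2: bounds for $t_*\le t\le t_0$.} Use the $L^\infty$ bound in (G3) for $t\le2t_*$ and the $L^1$ bound for $t\ge2t_*$. This gives
\[e^{(t-t_*)\Delta}v(t_*)\le\Gamma(t):=C\mu R^{K+1}t^{-d/2}.\]
Since $q_c>2$, we have
\begin{equation}\label{Gamma}
\int_{t_*}^\infty\Gamma^{\alpha-1}dt\le R^CS^{1-q_c}\le S^{-1},\qquad t^{m/2}\Gamma(t)\le1\quad(t\ge t_*).
\end{equation}
As $u(t_*)\le v(t_*)+2$, the choice of $t_0$ allows us to apply Lemma \ref{small}. It yields
\[u(t)\le4+2e^{(t-t_*)\Delta}v(t_*)\le4+2\Gamma(t)\qquad(t_*\le t\le t_0).\]
So (G1) holds on this interval. For $|x|\ge R$, \eqref{sep} gives $e^{(t-t_*)\Delta}v(t_*)\le CM+e^{-S}\le1$. So (G2) holds as well.

{\it Step 3: the hole is filled.} Let $D=u-U$, and put
\[f=v(t_*)-e^{t_*\Delta}\big(\chi(\cdot/\rho)U_0\big).\]
By \eqref{wsmall} and Duhamel's formula for $U-z$,
\[\|D(t_*)-f\|_1\lesssim e^{-S}+t_*M\lesssim M/S.\]
By \eqref{match}, $\int f=0$. By \eqref{rho} and \eqref{sep}, $\int|x||f|\lesssim\rho M\le M/S$. Hence $\|e^{t\Delta}f\|_1\lesssim t^{-1/2}M/S$.

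On $[t_*,t_0]$ we have $\partial_tD-\Delta D=VD$ with $0\le V\lesssim1+\Gamma^{\alpha-1}$. Gronwall's inequality and \eqref{Gamma} first give $\|D(t)\|_1\lesssim M$. We use this bound for the term containing $\Gamma^{\alpha-1}$ in Duhamel's formula, and find
\[\|D(t)\|_1\lesssim\frac MS\big(1+(t-t_*)^{-1/2}\big)+\int_{t_*}^t\|D(\sigma)\|_1\,d\sigma.\]
Thus $\|D(t_0/2)\|_1\lesssim M/S$. On $[t_0/2,t_0]$ we have $V\lesssim1$, so
\[\|D(t_0)\|_\infty\lesssim M/S\le R^{K+1}S^{-1/2}\eta.\]
For $|x|\ge2R$, Lemma \ref{tail} and (G2) give $|D(t_0,x)|\lesssim e^{-c|x|^2}$. With the lower bound in \eqref{Phi}, these two estimates imply
\begin{equation}\label{filled}
|u(t_0)-U(t_0)|\le\tfrac\eta2\Phi\qquad\text{in }\rd.
\end{equation}

{\it Step 4: bounds for $t\ge t_0$.} By \eqref{filled}, $u(t_0)\le(1-\frac\eta2)\Phi\le(1-e^{-R})\Phi$. Also $\|u(t_0)\|_1\le\|U(t_0)\|_1+CM\le R^{d+1}$. So $u$ is global and $u\le\Phi\le1$ for $t\ge t_0$. This completes \eqref{above}, (G1) and (G2). Lemma \ref{decay} and the monotonicity of the mass give (G3).

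By convexity, $\Phi-U$ and $\Phi-u$ are subsolutions of the linearized equation at $\Phi$. So \eqref{filled} and \eqref{upper} give, for $t\ge t_0$,
\[
\Phi-u(t)\le\mathcal T_t\big(\eta+1_{\{|x|\ge R/2\}}\big)+\eta\,\mathcal T_{t-t_0}1\lesssim\eta e^{\nu_+t}+e^{\alpha t}e^{t\Delta}1_{\{|x|\ge R/2\}}.
\]
On $[t_0,T]\times B_\ell$ the right side is $O(\eta e^{\nu_+T}+e^{\alpha T-cR^2/T})$. This tends to $0$ with $\lambda$, by \eqref{rates} and $T\lesssim\sqrt R$. Hence \eqref{below} holds.
\end{proof}

\subsection{Infinitely many scales}
\begin{proof}[\textbf{Proof of Theorem \ref{positive}}]
Put $u^{(0)}=U$. Let $u^{(n)}$ and $\rho_n$ be given by Proposition \ref{step} with $\tilde v=u^{(n-1)}$. For $0\le\vartheta\le1$, let $u^{(n,\vartheta)}$ be the solution with datum
\begin{equation}\label{data}
\vartheta\,\D^nU_0+\sum_{j=0}^{n-1}\D^j\big[(1-\chi(\cdot/\rho_{n-j}))U_0\big].
\end{equation}
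Then $u^{(n,\vartheta)}\le u^{(n,1)}=u^{(n)}$, so all these solutions are global.

{\it Claim:} If $\lambda$ is small, then $u^{(n,1)}(T,0)-u^{(n,0)}(T,0)\ge\eps\varphi(0)$ for every $n\ge1$.

{\it Proof of Claim:} Let $w_j=\D^{-j}(u^{(n,1)}-u^{(n,0)})$ for $0\le j\le n$. These are nonnegative supersolutions of the linear heat equation, and $w_n(0)=U_0$. Fix $c_2>0$, independent of $\lambda$, such that $\min(U_0,\eps\varphi)\ge c_2$ on $B_1$.

Let $j<n$, and suppose that $w_{j+1}(t')\ge c_2$ on $B_1$ for some $t'\in\{0,T\}$. Then $w_j(\lambda^2t')\ge c_2\lambda^{-m}$ on $B_\lambda$. Since $\lambda^2T\le t_0/2$, the heat kernel gives $w_j(t_0)\ge c\mu$ on $B_\ell$. By comparison $\D^{-j}u^{(n)}\ge u^{(n-j)}$, so $\D^{-j}u^{(n)}$ satisfies \eqref{below}. Lemma \ref{growth} and \eqref{rates} now give
\[w_j(T)\ge\min\big(c\mu e^{\nu_-(T-t_0)},\eps\big)\varphi=\eps\varphi.\]
In particular $w_j(T)\ge c_2$ on $B_1$. The claim follows by downward induction on $j$.

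We now fix $\lambda$ and allow constants to depend on it. By (G1) and \eqref{above}, the $u^{(n)}$ are uniformly bounded on $[t,\infty)\times\rd$ for each $t>0$, and $u^{(n)}\le2\lambda^{-m}$ for $t\ge t_*$. Let $M_j$ be the supremum of $u^{(n)}(t,x)$ over all $n$, all $t$ and $|x|\ge\lambda^jR$. Then $M_0\le6$, and \eqref{above} gives $M_j\le\lambda^{-m}(M_{j-1}+2)$. So $M_j\lesssim\lambda^{-jm}$. Using Lemma \ref{tail} for $|x|\ge2R$, we get
\begin{equation}\label{dom}
0\le u^{(n,\vartheta)}(t,x)\le G(x):=C|x|^{-m}e^{-c|x|^2}\qquad(0\le t\le1).
\end{equation}
The function $G$ lies in $L^q$ for $1\le q<q_c$, and in particular in $L^\alpha$.

Choose a subsequence along which $\rho_{n-j}\to r_j\in[\lambda S,1]$ for every $j$. Along it, and for any choice of $\vartheta=\vartheta_n$, the data \eqref{data} converge for $x\ne0$ to
\[u_0=\sum_{j=0}^\infty\D^j\big[(1-\chi(\cdot/r_j))U_0\big].\]
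The $j$-th term is smooth and supported in $B_{\lambda^jR}$. So $u_0$ is smooth off the origin and supported in $B_R$, and $0\le u_0\le G$.

Passing to a further subsequence, we may assume that $u^{(n,0)}(T,0)$ converges to some $L$. Let $0\le\delta\le\eps\varphi(0)$. By the claim and continuity in $\vartheta$, there is $\vartheta_n$ with
\[u^{(n,\vartheta_n)}(T,0)=u^{(n,0)}(T,0)+\delta.\]
A subsequence of $u^{(n,\vartheta_n)}$ converges locally uniformly in $(0,\infty)\times\rd$ to a classical solution $u_\delta$ with $u_\delta(T,0)=L+\delta$. So the solutions $u_\delta$ are distinct.

By \eqref{dom} we may pass to the limit in Duhamel's formula:
\[u_\delta(t)=e^{t\Delta}u_0+\int_0^te^{(t-\sigma)\Delta}u_\delta(\sigma)^\alpha\,d\sigma\qquad(0<t\le1).\]
Hence $u_\delta>0$, and $u_\delta(t)\to u_0$ in $L^1$ as $t\to0$. Since $u_\delta\le G$, we get $u_\delta\in C([0,1],L^q)$ for $1\le q<q_c$. For $t\ge t_0$, $u_\delta$ is a bounded solution with integrable datum, so it remains continuous in $L^q$. This proves the theorem.
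\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math., 196 (2022), pp. 415--455.
\bibitem{BHI} D. G. Bhimani, S. Haque and M. Ikeda, \emph{On the Hardy-H\'enon heat equation with an inverse square potential}, arXiv preprint, 2024.
\bibitem{BC} H. Brezis and T. Cazenave, \emph{A nonlinear heat equation with singular initial data}, J. Anal. Math., 68 (1996), pp. 277--304.
\bibitem{BCMR} H. Brezis, T. Cazenave, Y. Martel and A. Ramiandrisoa, \emph{Blow up for $u_t-\Delta u=g(u)$ revisited}, Adv. Differential Equations, 1 (1996), pp. 73--90.
\bibitem{CDNW} T. Cazenave, F. Dickstein, I. Naumkin and F. B. Weissler, \emph{Perturbations of self-similar solutions}, arXiv:1805.04466.
\bibitem{CITT} N. Chikami, M. Ikeda, K. Taniguchi and S. Tayachi, \emph{Unconditional uniqueness and non-uniqueness for Hardy-H\'enon parabolic equations}, Math. Ann., 390 (2024).
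\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data}, arXiv:2503.14699.
\bibitem{F} A. Farina, \emph{On the classification of solutions of the Lane-Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl., 87 (2007), pp. 537--561.
\bibitem{FM} M. Fila and N. Mizoguchi, \emph{Multiple continuation beyond blow-up}, Differential Integral Equations, 20 (2007), pp. 671--680.
\bibitem{GV} V. A. Galaktionov and J. L. V\'azquez, \emph{Continuation of blowup solutions of nonlinear heat equations in several space dimensions}, Comm. Pure Appl. Math., 50 (1997), pp. 1--67.
\bibitem{GHLL} I. Glogi\'c, M. Hofmanov\'a, T. Lange and E. Luongo, \emph{Non-uniqueness of mild solutions to supercritical heat equations}, arXiv:2501.17032.
\bibitem{GS} J. Guillod and V. \v Sver\'ak, \emph{Numerical investigations of non-uniqueness for the Navier-Stokes initial value problem in borderline spaces}, J. Math. Fluid Mech., 25 (2023).
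\bibitem{HW} A. Haraux and F. B. Weissler, \emph{Non-uniqueness for a semilinear initial value problem}, Indiana Univ. Math. J., 31 (1982), pp. 167--189.
\bibitem{HM} K. Hisa and Y. Miyamoto, \emph{Non-uniqueness of positive solutions for supercritical semilinear heat equations without scale invariance}, arXiv:2510.27098.
\bibitem{JS} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal., 268 (2015), pp. 3734--3766.
\bibitem{QS} P. Quittner and P. Souplet, \emph{Superlinear Parabolic Problems}, 2nd ed., Birkh\"auser, 2019.
\bibitem{SW} P. Souplet and F. B. Weissler, \emph{Regular self-similar solutions of the nonlinear heat equation with initial data above the singular steady state}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 20 (2003), pp. 213--235.
\bibitem{T} B. T. Torebek, \emph{Nonuniqueness and failure of positivity preservation for doubly critical semilinear heat equations}, arXiv:2610.40315.
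\bibitem{W80} F. B. Weissler, \emph{Local existence and nonexistence for semilinear parabolic equations in $L^p$}, Indiana Univ. Math. J., 29 (1980), pp. 79--102.
\bibitem{W81} F. B. Weissler, \emph{Existence and non-existence of global solutions for a semilinear heat equation}, Israel J. Math., 38 (1981), pp. 29--40.
\end{thebibliography}
\end{document}
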